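\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
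\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Koll\'ar components]{Koll\'ar components: successive minima, approximation and minimal log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every klt singularity has a Koll\'ar component whose log discrepancy is bounded in terms of the dimension and the denominators of the boundary, as conjectured by Zhuang. The component can be chosen with normalized volume within any prescribed factor of the minimum, and no lower bound on the volume is assumed. We first prove an analogue of Minkowski's second theorem for functions on a klt singularity. We then use it to carry out Diophantine approximation in the space of valuations.
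\end{abstract}

\maketitle

\section{Introduction}

The log discrepancies of the divisors over a singular point govern many of its other invariants. Blickle, Schwede and Tucker showed that they bound the $F$-signature from above \cite[Section 6]{BST}. They observed that this says nothing for canonical singularities, and asked how the bound might be sharpened. One answer uses divisors that can be extracted in a controlled way. A \emph{Koll\'ar component} over a $d$-dimensional klt singularity $x\in X$ is the exceptional divisor $E$ of a plt blow-up, and it carries a log Fano pair $(E,\Delta_E)$. The $F$-signatures of the reductions of $X$ modulo large primes are at most $\hvol(E)/d!$, where
\[
\hvol(E)=A_X(E)\cdot(-K_E-\Delta_E)^{d-1}
\]
is Li's normalized volume \cite{Li,LLX}. Koll\'ar components always exist \cite{Xu14}, and the infimum of their normalized volumes is the local volume $\hvol(x,X)$ \cite{LX20}. These constructions give no control of $A_X(E)$, so uniformity is lost in passing from $X$ to $E$.

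Zhuang conjectured that some Koll\'ar component has log discrepancy bounded in terms of $d$, and proved this for $d\le 3$ \cite{Z1}. When the local volume is bounded away from zero, the conjecture follows from the boundedness theorem of Xu and Zhuang \cite{XZ24}; see also \cite{Z2}. It strengthens Shokurov's conjecture that minimal log discrepancies are bounded, which Landi has just proved with the sharp bound $d$ \cite{Landi}. However, a divisor computing the minimal log discrepancy need not be a Koll\'ar component. Another related advance is the boundedness of klt complements for $\epsilon$-lc Fano contractions \cite{OAI}. We use neither result.

In this paper we prove Zhuang's conjecture in all dimensions, in a stronger form. We state the results here without a boundary. They are proved below for pairs whose coefficients lie in a fixed finite set of rational numbers.

\begin{theoremA}[Theorem \ref{thm.main}]
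For each $d$ and $\epsilon>0$ there is a constant $C$ such that every $d$-dimensional klt singularity $x\in X$ in characteristic zero has a Koll\'ar component $E$ with
\[
A_X(E)\le C\qquad\text{and}\qquad \hvol(E)\le(1+\epsilon)\,\hvol(x,X).
\]
\end{theoremA}

\noindent The component can also be found among the lc places of a given pair.

\begin{theoremB}[Corollary \ref{cor.lcplace}]
Suppose that $X$ is klt, that $(X,D)$ is lc with lc center $x$, and that $nD$ is integral. Then some lc place of $(X,D)$ is a Koll\'ar component $E$ over $x$ with $A_X(E)$ bounded in terms of $\dim X$ and $n$.
\end{theoremB}

For toric singularities, Theorem A is a statement about lattice points near a ray, and it follows from the geometry of numbers. Our proof supplies substitutes for both lattices of the toric picture. The role of the character lattice is played by the following version of Minkowski's second theorem.

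\begin{theoremC}[Theorem \ref{thm.minima}]
Suppose that $x\in X=\Spec R$ is Gorenstein and klt. Let $v$ be the valuation of a Koll\'ar component close to the minimizer of $\hvol$, scaled so that $A_X(v)=1$. Then there are $f_1,\dots,f_d\in R$ with algebraically independent initial forms, and numbers $\lambda_i\ge v(f_i)$, such that
\[
\dim R/\{v>\lambda\}\le C(d)\prod_{i=1}^d(1+\lambda/\lambda_i)\qquad\text{for all }\lambda\ge0.
\]
\end{theoremC}

In Section \ref{sec.approx} we move $v$ to a valuation with bounded denominator, adjusting one coordinate $f_i$ at a time by Dirichlet's theorem. If a coordinate could not be moved, a vanishing theorem would produce more functions than Theorem C allows. In Section \ref{sec.kollar} we extract the resulting divisor and show that its minimal lc center has positive dimension. Induction then finishes the proof.

Several ideas are borrowed. Reducing a question on Fano varieties to one on lattice points is the strategy of \cite{Bir23b}, and successive minima of line bundles were introduced in \cite{AI}. The use of the projective cone follows \cite{Z2}. Lemma \ref{lem.ext} is the usual algebraic substitute for the Ohsawa--Takegoshi theorem. Lemma \ref{lem.kernel} imitates the relative Bergman kernel, and Proposition \ref{prop.move} is a quantitative form of the Koll\'ar--Shokurov connectedness argument.

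\section{Koll\'ar components and log discrepancies}
\label{sec.prelim}

We work over an algebraically closed field $\Bbbk$ of characteristic zero, and we fix integers $d\ge2$ and $n\ge1$. The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on $d$ and $n$ unless we say otherwise. A prime divisor over a variety is identified with its valuation, and a divisorial valuation is a positive rational multiple of one.

A divisor $E$ centered at a closed point $x$ of a klt pair $(X,\Delta)$ is a Koll\'ar component if and only if it is the only lc place near $x$ of some lc pair $(X,\Delta+D)$ with $D\ge0$. One can then take for $D$ a multiple of a general member of an $\fm_x$-primary ideal; see \cite{Xu14,LX20}.

We use the standard facts on varieties of Fano type from \cite{BCHM,PS}. Every MMP on them terminates, and nef divisors are semiample. Fano type is preserved by contractions. It is also preserved by extracting divisors of log discrepancy less than one for a generalized lc Calabi--Yau structure. The deeper results we need are collected next.

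\begin{theorem}\label{thm.known}
Fix the dimension, $n$ and $\epsilon>0$. The constants below depend only on these.
\begin{enumerate}[(a)]
\item \cite[Theorem 1.8]{Bir19} If $E$ is a Koll\'ar component over $x\in(X,\Delta)$ and $n\Delta$ is integral, then $E$ is an lc place of an lc pair $(X,B)$ near $x$ with $B\ge\Delta$ and $N(K_X+B)\sim0$.
\item \cite[Proposition 6.3]{Bir19} If $(Y,B)$ is projective and lc, $Y$ is of Fano type and $n(K_Y+B)\sim0$, then the discriminant b-divisor of any contraction $Y\to Z$ has coefficients in $\frac1q\Z$.
\item \cite[Theorem 1.4]{Fil} Let a projective generalized sub-pair with rational coefficients be $\Q$-linearly trivial over $Z$, and effective and generalized lc over the generic point of $Z$. Then its moduli b-divisor on $Z$ is b-nef.
\item \cite{BC} Let $Y\to Z$ be a Fano type contraction and $(Y,\Theta)$ a klt pair with $K_Y+\Theta\sim_\Q0$ over $Z$. If every divisor over $Y$ that is vertical over $Z$ has log discrepancy at least $\epsilon$, then the induced generalized pair on $Z$ is $\delta$-lc.
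\item \cite[Corollary 1.2, Theorem 1.8]{Bir21} If $(Z,\Gamma)$ is projective, $\Q$-factorial and $\epsilon$-lc, and $\Gamma\sim_\Q-K_Z$ is big, then $Z$ lies in a bounded family. Moreover $w(D)\le CA_{Z,\Gamma}(w)$ for all divisors $w$ over $Z$ and all effective $D\sim_\Q-2K_Z$.
\item \cite[Theorem 1.1]{Bir23a} If $Z$ is projective and $\epsilon$-lc, $J$ is a nef and big integral divisor, and $J-K_Z$ is pseudo-effective, then $|mJ|$ defines a birational map.
\item \cite[Theorem 1.1]{HMX} There is an integer $n'$ with the following property. If $\Theta,D\ge0$ have coefficients in $\frac1n\Z$, $D$ is $\Q$-Cartier and $(Y,\Theta+(1-\frac1{n'})D)$ is lc, then $(Y,\Theta+D)$ is lc.
\end{enumerate}
\end{theorem}

It is convenient to record log discrepancies by differential forms. A \emph{form} $\eta$ on a function field is a formal $m$-th root of a nonzero rational $m$-canonical form. Set $A_\eta(F)=1+\ord_F\eta$ and extend homogeneously. This function is unchanged by finite field extensions. We call $\eta$ \emph{klt on $Y$} if $A_\eta(u)>0$ for every divisorial $u$ with a center on $Y$. On a resolution of $Y$ where $\dv\eta$ has simple normal crossings, $h\eta$ is klt on $Y$ exactly when $h\in H^0(\lceil\dv\eta\rceil)$. In particular, if $\eta$ is klt on $Y$, then $\eta\wedge dt$ is klt on $Y\times\bA^1$. Also $A_{\eta\wedge dt/t}(u)\ge A_\eta(u|_Y)$ for $u$ centered on $Y\times\bA^1$.

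\begin{lemma}\label{lem.ext}
Let $P$ be a normal affine variety and $\eta$ a form with $\dv_P\eta\le0$. Let $Y$ be a union of components of the zero set of $g_1,\dots,g_k\in\cO(P)$. Suppose that at the generic points of $Y$ the variety $P$ is smooth, $\dv\eta=0$ and $dg=dg_1\wedge\dots\wedge dg_k\ne0$. Let $\eta_Y=\eta/dg$ be the residue. If $h\eta_Y$ is klt on $Y$, then $h$ is the restriction of a regular function on $P$.
\end{lemma}

\begin{proof}
Take a log resolution $\widetilde P$ of $\eta$ and of the ideal $(g_1,\dots,g_k)$ which is the blow-up of this ideal over the generic points of $Y$. Let $G$ be the divisor of the ideal. Let $F\le G$ be the part dominating the components of $Y$, which we may take to be smooth. Put $L=\dv\eta-kG$. It has coefficient $-1$ along $F$, and $H^1(\lceil L\rceil)=0$ by Kawamata--Viehweg vanishing. So sections of $(\lceil L\rceil+F)|_F$ lift to sections of $\lceil L\rceil+F$, and these are regular functions on $P$.

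Where $g_1$ generates the ideal, $(L+F)|_F$ is the divisor of $\eta_Y\wedge d(g_2/g_1)\wedge\dots\wedge d(g_k/g_1)$. Multiplied by $h$, this form is klt on $Y\times\bA^{k-1}$. Hence $h$ is a section of $(\lceil L\rceil+F)|_F$.
\end{proof}

The induction requires symmetries. A \emph{germ} consists of the strict henselization of a local ring of a variety in characteristic zero, a klt boundary $\Delta$ on it, and a group $G$ of ring automorphisms. We require $G$ to preserve $\Delta$ and to have finite orbits on divisors over the closed point $x$. Such a ring is the henselization of a closed point of a variety over an algebraically closed field, so the usual theory applies.

\begin{proposition}\label{prop.central}
For every $\epsilon>0$, a germ of dimension $d$ has a $G$-invariant Koll\'ar component $E$ with $\alpha(E,\Delta_E)\ge\frac1{2d}$ and $\hvol(E)\le(1+\epsilon)\hvol(x,X,\Delta)$.
\end{proposition}

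\begin{proof}
The normalized volume has a unique minimizer $v_*$ of log discrepancy one. It is quasi-monomial and $\gr_{v_*}$ is finitely generated \cite{Blu,Xu20,XZ21,XZ25}. Write it with $\Q$-linearly independent weights, and let $v$ be obtained by a small rational perturbation of the weights. By \cite[Theorem 2.17]{XZ26}, $v$ is given by a Koll\'ar component with $\delta(E,\Delta_E)\ge\frac12$. Thus $\alpha(E,\Delta_E)\ge\frac1{2d}$ by \cite{BJ}. The volume estimate holds by continuity.

Let $h_1,\dots,h_r$ lift homogeneous generators of $\gr_{v_*}$. They also lift generators of $\gr_v$ \cite[Lemma 2.10]{LX18}. If the perturbation is small, then $v(h)$ depends only on $v_*(h)$ as long as $v_*(h)\le\max v_*(h_i)$. Since $v_*$ is invariant, $v(\sigma h_i)=v(h_i)$ for $\sigma\in G$. Hence $v\circ\sigma\ge v$ for all $\sigma$, and $v$ is invariant.
\end{proof}

\begin{setting}\label{setting}
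In Sections \ref{sec.minima} and \ref{sec.approx}, $(X=\Spec R,\Delta)$ is a $d$-dimensional klt pair with $n(K_X+\Delta)\sim0$, and $\Omega$ is a form with $\dv\Omega=-\Delta$. We are given a Koll\'ar component $E$ over $x$ with $\alpha(E,\Delta_E)\ge\frac1{2d}$. Put $a=A_{X,\Delta}(E)\in\frac1n\Z$ and $v=\ord_E/a$. By Theorem \ref{thm.known}(a), after shrinking $X$, there are a bounded multiple $N\ge2$ of $n$ and $g\in R$ such that $v(g)=N$ and $(X,\Delta+\frac1N\dv g)$ is lc.
\end{setting}

Let $\fa=\{v\ge\ell\}$ for a sufficiently divisible integer $\ell$. For a valuation $u\ge0$ on $R$ put $\gamma(u)=u(\fa)/\ell$, so that $u\ge\gamma(u)v$ on $R$. Let $0\ne h\in\fm_x$, with strict transform $D_h$ on the plt blow-up $X'$. Then $D_h|_E\sim_\Q-v(h)(K_E+\Delta_E)$. By inversion of adjunction, the pair $(X',E+\Delta_{X'}+D_h/(2d\,v(h)))$ is lc near $E$. This gives $v(h)\ge\frac1{2d}$, and for $u$ centered at $x$ it gives
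\begin{equation}\label{eq.izumi}
\frac{u(h)}{v(h)}\le\gamma(u)+2d\big(A_{X,\Delta}(u)-\gamma(u)\big)\le 2d\,A_{X,\Delta}(u).
\end{equation}

Let $R_0=\gr_ER$, graded by $\ord_E$, and write $\bar h$ for the initial form of $h$. The extended Rees algebra defines a $\bG_m$-equivariant degeneration $\cX\to\bA^1_s$ of $(X,\Delta)$ to the klt cone $(X_0=\Spec R_0,\Delta_0)$; see \cite{LX20}. The relative form $s^{-a}\Omega$ restricts to a form $\Omega_0$ of weight $a$ with $\dv\Omega_0=-\Delta_0$.

\section{Successive minima}
\label{sec.minima}

\begin{theorem}\label{thm.minima}
In Setting \ref{setting} there are $f_1=g,f_2,\dots,f_d\in R$ and integers $N\le\lambda_1\le\dots\le\lambda_d$ such that $v(f_i)\le\lambda_i$, the initial forms $\bar f_i$ are algebraically independent, and
\[
\dim R/\{v>\lambda\}\le C\prod_{i=1}^d(1+\lambda/\lambda_i)\qquad(\lambda\ge0).
\]
\end{theorem}

The proof takes place on the projective cone $V=\Proj R_0[z]$. Let $E_\infty=\{z=0\}$, and let $\Delta_V$ and $D_g$ be the closures of $\Delta_0$ and $\dv\bar g$. The pair $(V,\Delta_V)$ is klt and $-(K_V+\Delta_V)\sim_\Q(a+1)E_\infty$ is ample. Put
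\[
B=\Delta_V+E_\infty+\tfrac1ND_g,\qquad H=aE_\infty+\tfrac1ND_g,\qquad A_\lambda(u)=A_{V,B}(u)+\lambda\,u(H).
\]
Then $N(K_V+B)\sim0$, the divisor $H\sim_\Q2aE_\infty$ is ample, and $U=V\setminus\Supp H$ is affine. Scales $\lambda$ are always rational.

Away from the vertex, $V$ is the quotient of $(X_0\setminus0)\times\bA^1$ by $\bG_m$. Hence, for homogeneous $h\in R_0$ and $s\deg h\le a$, the pair $(V,\Delta_V+E_\infty+s\,\overline{\dv h})$ is lc if the corresponding pair on $E$ is lc; see \cite[Section 3.1]{Z2}. In particular $(V,B)$ is lc, and it is klt on $U$. Degenerating an arbitrary element of $R_0$ to its part of top degree, and using the bound on $\alpha(E,\Delta_E)$, we obtain
\begin{equation}\label{eq.central}
u(D)\le4d\big(A_{V,\Delta_V+E_\infty}(u)+a\,u(E_\infty)\big)=4d\,A_1(u)
\end{equation}
for all effective $D\sim_\Q H$ and all divisors $u$ over $V$.

\subsection*{The fibration at a given scale}
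For $\lambda>N$ let $\cS_\lambda$ be the set of divisors $u$ over $V$ with $u(H)>0$ and $A_\lambda(u)\le1$. It is finite, since its members have log discrepancy less than one for the sub-klt pair $(V,B-\frac\lambda2H)$. Put
\[
\cR_\lambda=\{\phi\in\cO(U): u(\phi)\ge0\text{ for all }u\in\cS_\lambda\},\qquad L_\lambda=\operatorname{Frac}\cR_\lambda .
\]
These increase with $\lambda$, and $L_\lambda=\Bbbk(V)$ for large $\lambda$. We have $|u(\bar g)|\le Nu(H)$ for all $u$, so $\bar g\in\cR_\lambda$.

Extract $\cS_\lambda$ on a $\Q$-factorial Fano type model of $V$. Let $G$ be the sum of the components of $H$ that are not in $\cS_\lambda$. A $G$-MMP contracts only components of $G$. It ends with a Fano type variety $Y$ and a contraction $f\colon Y\to Z$ such that $G_Y=f^*G_Z$, with $G_Z$ effective and ample. We call $f$ the \emph{model at scale $\lambda$}. We have $\cR_\lambda=\cO(Z\setminus\Supp G_Z)$ and $L_\lambda=\Bbbk(Z)$, so $L_\lambda$ is algebraically closed in $\Bbbk(V)$. Every prime divisor on $Y$ outside $G_Y$ has $A_\lambda\le1$. Thus $B_Y-\lambda H_Y\ge0$ on the generic fiber.

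Let $f$ be the model at scale $\lambda'$ and let $w$ be a divisor over $Z$. A divisor $u$ \emph{lies over} $w$ if it restricts to $m_uw$ with $m_u\ge1$. For $0\le\lambda\le\lambda'$ put
\[
\alpha_\lambda(w)=\min_u A_\lambda(u)/m_u .
\]
Apply Theorem \ref{thm.known}(c) to the boundary $B-\lambda H$ with nef part $\lambda H$. It shows that $\alpha_\lambda$ is the log discrepancy function of a generalized sub-pair $(Z,B_\lambda+\mathbf M_\lambda)$ with $K_Z+B_\lambda+M_\lambda\sim_\Q0$ and $\mathbf M_\lambda$ b-nef. We have $B_0\ge0$ on $Z$, and $\alpha_0$ takes values in $\frac1q\Z$ by Theorem \ref{thm.known}(b). Let $h(w)$ be the least value of $u(H)/m_u$ among the $u$ computing $\alpha_0(w)$.

\begin{lemma}\label{lem.base}
\begin{enumerate}[(a)]
\item If $0<\lambda\le\lambda'$ and $A_\lambda(u)\ge\epsilon$ for all $u$ over $w$, then $\alpha_\lambda(w)\ge\delta$, where $\delta>0$ depends only on $d$ and $\epsilon$.
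\item There is a constant $T_0$ such that $\alpha_\lambda=\alpha_0+\lambda h$ for $\lambda\le\lambda'/T_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are clear if $f$ is birational. Otherwise work over a small neighborhood $Z'$ of the generic point of $w$ on a model of $Z$. Let $0\le s<\alpha_\lambda(w)$, and let $u$ over $w$ satisfy $A_\lambda(u)-sm_u\le1$. On a log resolution containing $u$, consider the sub-klt boundary
\[
\Theta=B-\lambda H+\lambda H'+sf^*w,
\]
where $H'\sim_\Q H$ is general with very small coefficients. Raise to nearly one the coefficients of the other divisors over $w$ and of the horizontal divisors exceptional over $Y$. An MMP over $Z'$ contracts exactly these divisors. We obtain a $\Q$-factorial Fano type contraction $Y_w\to Z'$ on which $\Theta\ge0$ is klt and $\Q$-linearly equivalent to $-K_{Y_w}$, and on which $u$ is the only divisor over $w$.

For (a), assume $\epsilon\le\frac12$, and choose $s$ and $u$ so that the minimum of $A_\lambda(u')-sm_{u'}$ over all $u'$ over $w$ equals $\epsilon$ and is attained at $u$. After shrinking $Z'$, all vertical divisors have log discrepancy at least $\epsilon$. Theorem \ref{thm.known}(d) gives $\alpha_\lambda(w)-s\ge\delta$.

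For (b), let $u$ compute $\alpha_\lambda(w)$ and take $s$ close to $\alpha_\lambda(w)$. Let $B^h$ be the horizontal part of $B$ on $Y_w$. Since $\lambda'H\le B$ on the generic fiber, $(Y_w,u+(1-\frac1{T_0})B^h)$ is lc. For large $T_0$, the pair $(Y_w,u+B^h)$ is then lc by Theorem \ref{thm.known}(g). This says that $u$ computes $\alpha_0(w)$, and the formula follows.
\end{proof}

The next result produces functions at any scale where the fibration is locally constant.

\begin{proposition}\label{prop.gap}
There is a constant $T>1$ with the following property. Suppose $\lambda>N$ and $L_\lambda=L_{T^2\lambda}=:L$, and put $\mu=T\lambda$. Then:
\begin{enumerate}[(a)]
\item $L$ is generated by elements of $H^0(V,C\mu H)$;
\item $A_\mu(u)\ge c$ for every divisor $u$ that is nontrivial on $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $T\ge T_0$, and let $f\colon Y\to Z$ be the model at scale $T^2\lambda$. The nontrivial restrictions to $L$ of the components of $H$ and of the members of $\cS_\mu$ have $\alpha_0<1$. Extract them on a $\Q$-factorial Fano type model $Z_1$ of $Z$. The trace $P$ of $\mathbf M_\mu$ on $Z_1$ is movable, so after a small modification we may assume it is nef. By Lemma \ref{lem.base}(b),
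\[
P\sim_\Q M_0+\mu\sum h(w)\,w .
\]
Here $h(w)>0$ whenever $w(G_Z)>0$, so $P$ is big. Let $Z_2\to Z_1$ extract the divisors with $A_{Z_1}<1/q$. They have $\alpha_0=0$. Hence $Z_2$ is $\Q$-factorial, of Fano type and $\frac1q$-lc. We write $P$ also for the pullback, which exceeds the trace of $\mathbf M_\mu$ by an effective divisor.

We claim that $K_{Z_2}+\frac12P$ is pseudo-effective if $T$ is large. If not, an MMP ends with a Mori fiber space $Z_3$ whose general fiber is $\frac1{2q}$-lc, hence bounded. So through a general point there is a curve $\Gamma$ in the smooth locus of $Z_3$, moving in a covering family, with $P\cdot\Gamma\le-2K_{Z_3}\cdot\Gamma\le C$. Thus $\mu h(w)\le C$ for every prime divisor $w$ on $Z_3$ that meets $\Gamma$. This constant does not depend on $T$.

Since $L=L_\lambda$, some $\phi\in\cR_\lambda$ is nonconstant on $\Gamma$. It has a pole along such a divisor $w$. Every $u$ over $w$ then has $u(H)>0$ and $A_\lambda(u)>1$. If $\alpha_0(w)=0$, Lemma \ref{lem.base} gives $\mu h(w)\ge T\delta$. If $\alpha_0(w)>0$, then $w$ lies on $Z_1$. It is therefore the restriction of a divisor on $V$ or of a member of $\cS_\mu$, and the only possibility left is a component of $D_g$. Then $w(\bar g)\ge1$, so $h(w)\ge1/N$ and $\mu h(w)\ge T$. Both cases are absurd for large $T$. This proves the claim, and so $K_{Z_2}+P$ is big.

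Define $\bar B$ on $Z_2$ by letting $K_{Z_2}+\bar B$ be the pullback of $K_{Z_1}+B_\mu$. Then $K_{Z_2}+P\sim_\Q-\bar B$. Moreover $\Supp\bar B\subseteq\Supp B_0$, because a divisor on $Z_1$ with $\alpha_0=1$ is the restriction of a divisor on $U$ and has $h=0$. Let $J$ be $-\bar B$ with its coefficients rounded up to $\frac1{2q}\Z$. Then $0\le J+\bar B\le\frac12B_0$, so $(Z_2,J+\bar B)$ is $\frac1{2q}$-lc, and
\[
J\sim_\Q K_{Z_2}+(J+\bar B)+P .
\]
A minimal model of $J$ is thus $\frac1{4q}$-lc and of Fano type. By Theorem \ref{thm.known}(f), $|mJ|$ is birational for a bounded multiple $m$ of $2q$.

Let $0\ne\phi\in H^0(Z_2,mJ)$. Along a divisor $w$ on $Z_1$, the coefficient of $J$ is at most $\alpha_\mu(w)-1+\frac1{2q}$, and it is at most $0$ if $\alpha_\mu(w)\le1$. The divisors of $Z$ outside $G_Z$ have $\alpha_\mu\le1$, so $\phi$ is regular on $U$. Suppose $\phi$ has a pole along a component $u$ of $H$, lying over $w$. Then $A_\mu(u)\ge\alpha_\mu(w)>1$, so $\mu u(H)>1/N$, and
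\[
-u(\phi)\le m\,m_u\alpha_\mu(w)\le mA_\mu(u)\le m(N+1)\,\mu\,u(H).
\]
This proves (a).

For (b) we may assume $A_\mu(u)<\min(\frac14,\frac1N)$. Then $u$ is an lc place of $(V,B)$ and lies in $\cS_\mu$. Its restriction is on $Z_1$, where $J$ has coefficient at most $-\frac14$. So $u(\phi)\ge1$. On the other hand, \eqref{eq.central} and (a) give $u(\phi)\le C\mu\,u(H)=CA_\mu(u)$.
\end{proof}

\subsection*{Counting functions}
Put $\theta_i=(N+1)T^{2i}$ for $i\ge0$, and call $i$ \emph{stable} if $L_{\theta_i}=L_{\theta_{i+1}}$. At most $d$ indices are not stable. Let $L^1\subsetneq\dots\subsetneq L^r=\Bbbk(V)$ be the fields that occur at stable indices, and let $L^0=\Bbbk$. Put $\mu_j=T\theta_i$ for the first stable $i$ with field $L^j$. Put $\sigma_1=1$, and for $j\ge2$ put $\sigma_j=\theta_{i+1}$ for the last stable $i$ with field $L^{j-1}$. Then
\[
\sigma_j\le\mu_j\le C\sigma_j,\qquad \mu_j\le\sigma_{j+1},\qquad L_{\sigma_j}=L^{j-1}\quad(j\ge2).
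\]
Let $F_j$ be a smooth projective model, mapping to $V$, of the geometric generic fiber over $L^j$. The functions $A_\lambda$ make sense for divisors over $F_j$.

\begin{lemma}\label{lem.width}
If $D\sim_\Q\sigma_jH$ is effective on $F_{j-1}$, then $u(D)\le CA_{\sigma_j}(u)$ for all divisors $u$ over $F_{j-1}$.
\end{lemma}

\begin{proof}
The case $j=1$ is \eqref{eq.central}. For $j\ge2$ we use descending induction, and write $\sigma=\sigma_j$. Take the model at scale $\sigma$. Over its base, run an MMP for the sum of the components of the trace of $H$ that are not in $\cS_{T\mu_j}$. This divisor contains the support of the pullback of an ample divisor on the base, so its relative Iitaka fibration has function field $L^j$. Passing to the geometric generic fiber over $L^{j-1}$, we get a contraction $Y'\to Z'$ of Fano type varieties with $B-\sigma H\ge0$ on all of $Y'$. Its geometric generic fiber is birational to $F_j$.

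The function $\alpha_\sigma$ defines a generalized Calabi--Yau pair with effective boundary on a small $\Q$-factorialization of $Z'$, which we again call $Z'$. Proposition \ref{prop.gap}(b) gives $A_\sigma(u)\ge c$ for all $u$ vertical over $Z'$, so $\alpha_\sigma\ge c$ by Lemma \ref{lem.base}(a). Mix in a small multiple of a klt Fano boundary and take a general member of the nef part. This gives a big boundary $\Gamma\sim_\Q-K_{Z'}$ with $\frac12\alpha_\sigma\le A_{Z',\Gamma}\le2\alpha_\sigma$.

By induction, $u(D)\le CA_\sigma(u)$ for all $u$ horizontal over $Z'$. (There are none if $j=r$.) So for a small constant $c_0$, the effective boundary $B-\sigma H+c_0D$ with nef part $(1-c_0)\sigma H$ is generalized lc over the generic point of $Z'$. By Theorem \ref{thm.known}(c) it induces a generalized Calabi--Yau pair on $Z'$ with effective boundary and log discrepancies
\[
\alpha'(w)=\inf_u\,\big(A_\sigma(u)-c_0\,u(D)\big)/m_u .
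\]
On a resolution, the sum of its nef part and the pullback of $-K_{Z'}$ is big. So there is an effective $D'\sim_\Q-2K_{Z'}$ with $w(D')\ge A_{Z'}(w)-\alpha'(w)$ for all $w$. Theorem \ref{thm.known}(e) now gives $\alpha'\ge-C\alpha_\sigma$. For $u$ over $w$ we conclude that\[
A_\sigma(u)-c_0\,u(D)\ge-Cm_u\alpha_\sigma(w)\ge-CA_\sigma(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.minima}]
Let $k_j$ be the transcendence degree of $L^j$. Apply Lemma \ref{lem.width} to the blow-up of a general point. It shows that a nonzero section of $\lambda H$ on $F_{j-1}$ vanishes to order at most $C\lambda/\mu_j$ along a general fiber of the fibration defined by $L^j$. That fiber has trivial normal bundle, so
\[
h^0(F_{j-1},\lambda H)\le(1+C\lambda/\mu_j)^{k_j-k_{j-1}}\,h^0(F_j,\lambda H).
\]
Elements of $R_0$ of degree at most $\lambda a$ are sections of $\lambda H$, and $F_r$ is a point. This proves the inequality of the theorem, with $\lambda_i$ any integer comparable to $\mu_j$ for $k_{j-1}<i\le k_j$.

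Every element of $H^0(C\mu_jH)$ has the form $h/\bar g^m$, where $h$ and $\bar g^m$ have degree at most $C'a\mu_j$. By Proposition \ref{prop.gap}(a), the homogeneous elements of degree at most $C'a\mu_j$ therefore generate a field of transcendence degree at least $k_j$. Choose the $\bar f_i$ among them successively, starting with $\bar g$, and lift them to $R$.
\end{proof}

\begin{remark}
The bound on the Cartier index in Setting \ref{setting} is needed. The theorem fails for the surface singularities $\frac1r(1,1)$ as $r\to\infty$. In Section \ref{sec.kollar} we pass to the index one cover.
\end{remark}

\section{Approximation by divisors of bounded log discrepancy}
\label{sec.approx}

We keep Setting \ref{setting} and the data of Theorem \ref{thm.minima}. Fix an integer $\Lambda_0\ge1$ and put $\Lambda=\Lambda_0\lambda_2$. \emph{In this section constants may also depend on $\Lambda_0$.}

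\begin{theorem}\label{thm.approx}
There are an integer $m\le C$ and a divisorial valuation $u$ centered at $x$, with values in $\frac1m\Z$, such that
\[
A_{X,\Delta}(u)=1,\qquad u(g)=N,\qquad \gamma(u)>1-\frac1{m\Lambda}.
\]
In particular, the divisor underlying $u$ has log discrepancy at most $m$, and it is an lc place of $(X,\Delta+\frac1N\dv g)$.
\end{theorem}

We work on $X\times\bA^1_t$. Let $\bF=\Bbbk(X)(t)$ and $K_k=\Bbbk(t,f_1,\dots,f_k)$. We consider divisorial valuations $u$ of $\bF$ with $u(t)=1$, $u(g)=N$ and $u\ge0$ on $R$. Put $A(u)=A_{\Omega\wedge dt/t}(u)$. Then $A(u)\ge A_{X,\Delta}(u|_X)\ge u(g)/N=1$. Define
\[
W(u)=A(u)-1+\Lambda\max\{1-\gamma(u),0\}\ \ge0 .
\]
If $W(u)\le1$, then $A(u)\le2$ and $\gamma(u)\ge\frac12$, and \eqref{eq.izumi} gives
\begin{equation}\label{eq.compare}
v/2\le u\le4d\,v\qquad\text{on }R.
\end{equation}
We first need a similar bound for differentials. Write $df=df_1\wedge\dots\wedge df_k$, and let $\Psi_k(u)=A_{df\wedge dt/t}(u|_{K_k})$.

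\begin{lemma}\label{lem.kernel}
If $W(u)\le1$, then $\Psi_k(u)\le C\lambda_k$ for $1\le k\le d$.
\end{lemma}

\begin{proof}
Let $Y$ be the component of $X\times_{\bA^k}X$ that contains the diagonal, and let $\eta=\Omega\wedge(\Omega'/df')$ be the residue form on it. Define $Y_0$ and $\eta_0$ in the same way from $X_0$ and the $\bar f_j$. We will find $\kappa\in\cO(Y)$ such that $\kappa\eta$ is klt on $Y$ and the restriction $b\in R$ of $\kappa$ to the diagonal satisfies $v(b)\le C\lambda_k$.

We start on the cone. Take a projective log resolution of $Y_0$ that maps to $V\times V$ and has a morphism $\pi=(\bar f_1,\dots,\bar f_k)$ to $(\bP^1)^k$. Let $H_1$ and $H_2$ be the two pullbacks of $(a+1)E_\infty$, and put $L=\dv\eta_0+H_1+H_2$. Since $(V,\Delta_V)$ is klt, so is the product of two copies of its generic fiber over $(\bP^1)^k$. Hence $1$ is a section of $\lceil L\rceil$ over the generic point of $(\bP^1)^k$.

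By Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity, the sheaf $\pi_*\cO(\lceil L\rceil)\otimes\cO(k,\dots,k)$ is globally generated. Let $P_\infty$ be the sum of the polar divisors of the $\bar f_j$. Then some section $\kappa_0$ of $\lceil L\rceil+kP_\infty$ is nonzero on the diagonal. The form $\kappa_0\eta_0$ is klt on $Y_0$, so $\kappa_0\in\cO(Y_0)$ by Lemma \ref{lem.ext}. The form $\eta_0$ has weight $2a-\sum\deg\bar f_j$. Evaluating on the divisorial valuation $-\deg$ of $Y_0$ gives
\[
\deg\kappa_0+2a-\sum\deg\bar f_j<2(a+1)+k\sum\deg\bar f_j .
\]
Thus $\deg\kappa_0\le Ca\lambda_k$. Passing to a homogeneous component, we may assume that $\kappa_0$ is homogeneous.

Now do the same construction in the family $\cX$, using the functions $s^{-\ord_Ef_j}f_j$. We get $\cY\subseteq\cX\times_{\bA^1}\cX$ with a form $\widetilde\eta$. The variety $Y_0$ is a generically reduced component of $\{s=0\}$, and $\widetilde\eta/s$ has residue $\eta_0$ along it. On an equivariant log resolution, $H^1(\lceil\dv(\widetilde\eta/s)\rceil)=0$. So $\kappa_0$ lifts to a homogeneous section of $\lceil\dv\widetilde\eta\rceil$, which lies in $\cO(\cY)$ by Lemma \ref{lem.ext}. Its restriction to $s=1$ is the required $\kappa$, since $\ord_Eb=\deg\kappa_0$.

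Choose smooth models of $\bF$ and $K_k$ on which $u$ and its restriction are divisors. Near a general point of the divisor $u$, the map between them is $(y,z,z')\mapsto(y^e,z)$ in \'etale coordinates. The branch of the fiber square that contains the diagonal has coordinates $(y,z,z',z'')$. Let $\tilde u$ be the order along $y=0$ on this branch, scaled so that $\tilde u(t)=1$. It is centered on $Y\times\bA^1$. Comparing logarithmic volume forms gives $A_{\eta\wedge dt/t}(\tilde u)=2A(u)-\Psi_k(u)$, and restricting to the diagonal gives $\tilde u(\kappa)\le u(b)$. Since $\kappa\eta$ is klt on $Y$, we get $\Psi_k(u)\le2A(u)+u(b)$. Now apply \eqref{eq.compare}.
\end{proof}

Fix $1\le k\le d$ and write $K=K_k$. Let $w$ be a valuation of the algebraic closure $\bar K$ that is divisorial on $K$, with $w(t)=1$ and $w(g)=N$. A \emph{place} is an extension of $w$ to a factor of $\bF\otimes_K\bar K$ whose restriction to $\bF$ is divisorial and nonnegative on $R$. The decomposition group of $w$ over $K$ acts on places and preserves $W$. Conjugates are taken with respect to this group.

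Suppose $k<d$. The restriction of a place to $\bar K(f_{k+1})$ has transcendental residue extension. It is therefore the Gauss valuation of a disc $D(\beta,r)=\{w(\,\cdot-\beta)\ge r\}$ with $\beta\in\bar K$ and $r\in\Q$. We call this the disc of the place.

\begin{proposition}\label{prop.move}
There is an integer $M\le C$ such that the following hold for every place $u$ with $\tau:=W(u)\le1$.
\begin{enumerate}[(a)]
\item If $k=d$, then $u$ has at most $M$ conjugates.
\item If $u$ has disc $D(\beta,r)$, and $s\in\Q$ satisfies $M|s-r|\le1$, then some place with disc $D(\beta,s)$ has $W\le\tau+M|s-r|$.
\item If $k<d$ and $0<\rho\le1$ is rational, then some place with $W\le\tau+\rho$ has a disc with at most $M$ conjugates.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K'$ be a sufficiently large finite extension of $K$, and let $O$ be the valuation ring of $w$ in $K'$. Let $\cR$ be the subring of $\bF\otimes_KK'$ generated by $R$ and $O$. Put $\fb=\fa+(t^\ell)$, so that $W=A-1+\Lambda-\frac\Lambda\ell u(\fb)$. Take a sufficiently high log resolution $\widetilde\cY$ of $\Spec\cR$, and let $F$ be the divisor of $\fb$ on it. Fix a rational $\rho\in(0,1]$, and put
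\[
\Theta=-\dv(\Omega\wedge dt/t)+\tfrac\Lambda\ell F+(\tau+\rho+1-\Lambda)\dv t .
\]
The horizontal coefficients of $\Theta$ are less than one. Along a vertical divisor of multiplicity $e$ in $\dv t$, the coefficient is $1-e(W-\tau-\rho)$. Write $\lfloor\Theta\rfloor=\Sigma-Q$ with $\Sigma,Q\ge0$ having no common component. Then $\Sigma$ is supported on the vertical divisors with $W\le\tau+\rho$.

Let $u_1,\dots,u_r$ be some conjugates of $u$, realized as divisors on $\widetilde\cY$. Consider functions $\phi_1,\dots,\phi_p$ on $\Sigma$, each given on every connected component by a rational function that is regular along that component.

\begin{claim*}
Suppose $\min_ju_j(\sum a_i\phi_i)\le\min_iw(a_i)+\rho$ for all $a_i\in K'$. Then $p\le M$, for a constant $M$.
\end{claim*}

Since $-(K_{\widetilde\cY}+\Theta)$ is relatively nef, $H^1(Q-\Sigma)=0$. So $\phi_i$ lifts to $h_i\in H^0(Q)$. The coefficient of $\Sigma$ along $u_j$ shows that $u_j(h_i-\phi_i)>\rho$. Hence the $h_i$ satisfy the same inequality as the $\phi_i$. From $h_i\in H^0(Q)$ and $W\le A+\Lambda$ we see that $t^\Lambda h_i\,\Omega\wedge dt/t$ is klt on $\Spec\cR$.

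The scheme $\Spec\cR$ is a union of components of the subscheme of $X\times\Spec O$ where the two pullbacks of $f_1,\dots,f_k$ agree. Write a generator of the canonical module of $O$ as $\vartheta\,df\wedge dt/t$, so that $w(\vartheta)>-\Psi_k(u)$. The residue form on $\Spec\cR$ is then $\pm\vartheta\,\Omega\wedge dt/t$. By Lemma \ref{lem.ext}, $h_i'=t^\Lambda h_i/\vartheta$ lies in $\cR$. Put $\nu=\min_ju_j$. By Lemma \ref{lem.kernel},
\[
\nu\Big(\sum a_ih_i'\Big)\le\min w(a_i)+\mu,\qquad\text{where }\mu=C(\Lambda+\lambda_k).
\]

The $O$-module $\cR/\{\nu>\mu\}$ is generated by the image of $R$, and it is finitely generated by \eqref{eq.compare}. Its submodule generated by the $h_i'$ needs $p$ generators. Since $O$ is a discrete valuation ring, the module itself needs at least $p$ generators. Choose $e_1,\dots,e_p\in R$ that are part of a minimal generating set. Then $\nu(\sum a_ie_i)\le\min w(a_i)+\mu$ for all $a_i\in K'$.

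Take for the $a_i$ polynomials in $f_1,\dots,f_k$, not all zero, of degree at most $\mu$ when $f_j$ has weight $\lambda_j$. The $\bar f_j$ are algebraically independent, so a nonzero $a_i$ has $v(a_i)\le\mu$. By \eqref{eq.compare} we get $v(\sum a_ie_i)\le C\mu$. Hence
\[
p\prod_{j\le k}\frac{\mu}{k\lambda_j}\le\dim R/\{v>C\mu\}\le C\prod_{j\le d}(1+C\mu/\lambda_j).
\]
We have $\mu\ge\lambda_j$ for $j\le k$, and $\mu\le C\lambda_j$ for $j>k$. This proves the claim.

For (a), the scheme $\widetilde\cY$ has dimension one, and distinct conjugates are distinct connected components of $\Sigma$. Apply the claim to their characteristic functions.

For (b), assume $s\ne r$ and take $\rho=M|s-r|$. We may suppose that $\beta,t^s\in K'$ and that $\psi=(f_{k+1}-\beta)/t^s$ is a morphism $\widetilde\cY\to\bP^1_O$. If the assertion fails, no component of $\Sigma$ dominates the special fiber of $\bP^1_O$. So the connected component of $\Sigma$ containing $u$ maps to a point. This point is $0$ if $s<r$ and $\infty$ if $s>r$. Put $\phi=\psi$ or $\phi=1/\psi$ accordingly. Then $\phi$ is regular along that component, and
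\[
u\Big(\sum_{i=0}^Ma_i\phi^i\Big)=\min_i\big(w(a_i)+i|s-r|\big)\le\min_i w(a_i)+\rho .
\]
The $M+1$ functions $\phi^i$, extended by zero to the other components, contradict the claim.

For (c), suppose that the disc $D(\beta,r)$ of $u$ has more than $M$ conjugates. Let $s<r$ be the largest number such that $D(\beta,s)$ has at most $M$ conjugates. It exists because $D(\beta,0)$ is invariant. The open disc $\{w(\,\cdot-\beta)>s\}$ has more than $M$ conjugates. Suppose that no place with $W\le\tau+\rho$ has disc $D(\beta,s)$. As in (b), the connected component of $\Sigma$ containing $u$ then lies over this open disc, and similarly for the conjugates of $u$. So $\Sigma$ has more than $M$ connected components that contain conjugates of $u$. Their characteristic functions contradict the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.approx}]
Choose integers $Q_{d-1},Q_{d-2},\dots,Q_1\ge M$, in this order, so large that
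\[
\sum_{k=1}^{d-1}\frac{2M^{d+1}}{Q_k}\prod_{i>k}Q_i<\frac1n .
\]
We construct valuations $u_k$ of $\bF$ and integers $m_k$ such that $u_k$ has values in $\frac1{m_k}\Z$ on $K_k$, and
\[
m_{k+1}\le MQ_km_k,\qquad W(u_{k+1})\le W(u_k)+\frac{2M}{Q_km_{k+1}} .
\]
Let $u_1$ be the Gauss extension of $v$ with $u_1(t)=1$. Then $W(u_1)=0$ and $m_1=1$. The inequalities above keep $W(u_k)<1$ throughout.

Given $u_k$, extend it to a place over a valuation $w$ of $\bar K_k$. By Proposition \ref{prop.move}(c), after an arbitrarily small increase of $W$ we may assume that its disc $D(\beta,r)$ has at most $M$ conjugates. The disc is then invariant over an extension $L$, of degree at most $M$, of the henselization of $K_k$. Replacing $\beta$ by the average of its conjugates over $L$, we may assume $\beta\in L$. The values of $w$ on $L$ lie in $\frac1{jm_k}\Z$ for some $j\le M$.

By Dirichlet's theorem there are $q\le Q_k$ and $s\in\frac1{qjm_k}\Z$ with $|s-r|\le1/(Q_kqjm_k)$. Put $m_{k+1}=qjm_k$. Let $u_{k+1}$ be the restriction to $\bF$ of a place with disc $D(\beta,s)$, given by Proposition \ref{prop.move}(b). It has the required properties.

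By Proposition \ref{prop.move}(a), the local degree of $u_d$ over $K_d$ is at most $M$. So $u_d$ has values in $\frac1m\Z$ for a multiple $m$ of $m_d$ with $m\le Mm_d\le C$. The choice of the $Q_k$ gives $W(u_d)<\frac1{nm}$. Since $A(u_d)\in\frac1{nm}\Z$, it follows that $A(u_d)=1$ and $\Lambda(1-\gamma(u_d))<\frac1m$. Take $u=u_d|_X$.
\end{proof}

\section{Minimal log discrepancies of Koll\'ar components}
\label{sec.kollar}

The divisor of Theorem \ref{thm.approx} is an lc place, but it need not be a Koll\'ar component. We will correct it along a minimal lc center. Constants again depend only on $d$ and $n$. Let $n'$ be as in Theorem \ref{thm.known}(g), chosen to work in all dimensions up to $d$.

\begin{lemma}\label{lem.acc}
Let $(Y,\Theta)$ be klt of dimension at most $d$, and let $S\ge0$ be $\Q$-Cartier. Suppose that $\Theta$ and $S$ have coefficients in $\frac1n\Z$, and that $(Y,\Theta+S)$ is lc with a closed point $y$ as an lc center. Put $\Theta'=\Theta+(1-\frac1{n'})S$. Let $F$ be a divisor centered at $y$ which is an lc place of some lc pair with boundary at least $\Theta'$. Then $F$ is an lc place of $(Y,\Theta+S)$, and
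\[
\ord_FS=A_{Y,\Theta}(F)=n'A_{Y,\Theta'}(F).
\]
\end{lemma}

\begin{proof}
Extract $F$ on a model $Y'$ with $-F$ relatively ample. The pair $(Y',F+\Theta')$ is lc, hence so is $(Y',F+\Theta+S)$. Let $u$ be an lc place of $(Y,\Theta+S)$ centered at $y$. Its log discrepancy for the pair on $Y'$ is $-A_{Y,\Theta+S}(F)\,u(F)$, and $u(F)>0$. So $A_{Y,\Theta+S}(F)=0$, and the formulas follow.
\end{proof}

\begin{lemma}\label{lem.gap}
In the situation of Lemma \ref{lem.acc}, suppose that $\dim Y=d$ and $S$ is integral. Then $(Y,\Theta+S)$ has an lc place $u'$ centered at $y$ such that $u'(D)\ge c\,u'(S)$ for every effective divisor $D\ni y$ of the form $\dv h-jS$ with $j\in\Z$.
\end{lemma}

\begin{proof}
Pass to a cover, \'etale in codimension one, on which $S$ and $n(K_Y+\Theta)$ are Cartier. Apply Proposition \ref{prop.central} and Theorem \ref{thm.approx} to $(Y,\Theta')$, with $\Lambda_0=1$ and with $nn'$ in place of $n$. By Lemma \ref{lem.acc} we obtain an lc place $F$ with $\ord_FS\le C$. On the cover $D$ is Cartier, so $\ord_FD\ge1$. Restrict $F$ to $Y$.
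\end{proof}

\begin{theorem}\label{thm.main}
Let $x\in(X,\Delta)$ be a klt singularity of dimension at most $d$ with $n\Delta$ integral, and let $\epsilon>0$. Then there is a Koll\'ar component $F$ over $x$ such that
\[
A_{X,\Delta}(F)\le C(d,n,\epsilon)\qquad\text{and}\qquad\hvol(F)\le(1+\epsilon)\,\hvol(x,X,\Delta).
\]
For a germ with group $G$, the component can be chosen $G$-invariant.
\end{theorem}

\begin{proof}
We prove the statement for germs by induction on the dimension. In dimension one, take $F=x$. So let $\dim X=d\ge2$.

Every element of $G$ lifts to the index one cover of $n(K_X+\Delta)$, and the lifts form a group containing the Galois group. An invariant Koll\'ar component on the cover descends to one whose log discrepancy is no larger \cite{LX20}. Both normalized volumes in the statement are divided by the degree \cite{XZ21}. We may therefore assume $n(K_X+\Delta)\sim0$.

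By Proposition \ref{prop.central} we are in Setting \ref{setting}, with $v$ invariant and $\hvol(v)$ as close to the minimum as we like. Apply Theorem \ref{thm.approx} with a large $\Lambda_0$, to be chosen in terms of $d$, $n$ and $\epsilon$. We obtain $u$ and $m$. Put $\delta=1/(m\Lambda)$, and let $a'\le m$ be the log discrepancy of the divisor underlying $u$.

\emph{Step 1: extracting the orbit.}
Each $G$-conjugate of $u$ has $\gamma>1-\delta$ and has values in $\frac1m\Z$. Since $\Lambda\ge N$, its value on $g$ is at least $N$. So all conjugates are lc places of $(X,\Delta+\frac1N\dv g)$. By \cite{BCHM} there is an equivariant model $Y\to X$ whose fiber over $x$ is the sum $S$ of the corresponding divisors, with $-S$ relatively ample. The pair $(Y,\Delta_Y)$ is klt, $(Y,\Delta_Y+S)$ is lc, and $K_Y+\Delta_Y+S\sim_\Q a'S$.

Let $\nu$ be the minimum of the conjugates of $u$. If $u'$ is an lc place of $(Y,\Delta_Y+S)$, scaled so that $A_{X,\Delta}(u')=1$, then
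\begin{equation}\label{eq.above}
u'(S)=1/a'\qquad\text{and}\qquad u'\ge\nu\ge(1-\delta)v\quad\text{on }R.
\end{equation}
By \cite[Theorem 6.6]{Amb}, $(Y,\Delta_Y+S)$ has a unique minimal lc center $Z$. It is $G$-invariant, and every lc center contains it.

We will use the following tie-breaking. Let $\fc$ be an ideal cosupported on $Z$, and let $s$ be the minimum of $u'(S)/u'(\fc)$ over the lc places with center $Z$. For $0<\eta\ll1$, the triple
\begin{equation}\label{eq.tie}
\big(Y,\ \Delta_Y+(1-\eta)S,\ \fc^{\eta s}\big)
\end{equation}
is lc, and its lc places are exactly those attaining this minimum. Its anti-log canonical class is semiample over $X$ on the blow-up of $\fc$.

\emph{Step 2: $\dim Z>0$.}
Suppose that $Z=\{y\}$. Let $u'$ be given by Lemma \ref{lem.gap}, scaled as in \eqref{eq.above}. For $0\ne h\in R$ put $j(h)=a'\nu(h)$, and let $D_h$ be the effective divisor $\dv h-j(h)S$. If $y\in D_h$, then
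\[
\frac cm\le\frac c{a'}\le u'(D_h)=u'(h)-\nu(h)\le C\delta\,v(h)=\frac{C\,v(h)}{m\Lambda},
\]
by \eqref{eq.izumi} and \eqref{eq.above}. So there is a constant $c_1>0$, independent of $\Lambda_0$, such that $h$ generates $\cO_Y(-j(h)S)$ at $y$ whenever $v(h)<c_1\Lambda$.

Let $\mathcal V$ be the span of the monomials $g^if_2^{i'}$ with $iN\le c_1\Lambda/3$ and $i'\lambda_2\le c_1\Lambda/3$. Then $\dim\mathcal V\ge c\,\Lambda_0\Lambda$, and every nonzero $h\in\mathcal V$ has $v(h)<c_1\Lambda$. Hence $j(h)$ is a multiple of the Cartier index $n_y$ of $S$ at $y$. Two elements of $\mathcal V$ with the same value of $j$ have a nontrivial combination that vanishes at $y$ as a section of $\cO_Y(-jS)$. This combination is zero or has larger $j$. Since $\nu\le Cv$, it follows that
\[
\dim\mathcal V\le1+C\Lambda\,a'/n_y .
\]

Now apply Nadel vanishing to the triple \eqref{eq.tie} with $\fc=\fm_y$ and to the divisor $-n_yS$. The non-klt locus is $\{y\}$, and the divisor is Cartier there. We get $h\in\fm_x$ generating $\cO_Y(-n_yS)$ at $y$. So $n_y/a'=\nu(h)\ge v(h)/2\ge\frac1{4d}$, and $\dim\mathcal V\le C\Lambda$. This is a contradiction once $\Lambda_0$ exceeds a constant depending on $d$ and $n$.

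\emph{Step 3: induction.}
Consider the strict henselization of $Y$ at the generic point of $Z$, with the boundary $\Theta'=\Delta_Y+(1-\frac1{n'})S$. Take as group all automorphisms that extend elements of $G$. This is a germ of dimension less than $d$. By induction it has an invariant Koll\'ar component with bounded log discrepancy, which descends to a $G$-invariant divisor $F$ over $Y$ with center $Z$. By Lemma \ref{lem.acc}, $F$ is an lc place of $(Y,\Delta_Y+S)$ and $\ord_FS\le C$. Thus
\[
A_{X,\Delta}(F)=a'\ord_FS\le Cm .
\]

At the generic point of $Z$, the divisor $F$ is the only one that computes the log canonical threshold of some primary ideal $\fc$ with respect to $(Y,\Theta')$. On lc places of $(Y,\Delta_Y+S)$ we have $A_{Y,\Theta'}(u')=u'(S)/n'$. Hence $F$ is the only lc place of the triple \eqref{eq.tie} for this $\fc$. Replace $\fc$ by general members, add a general member of the semiample anti-log canonical class, and push forward to $X$. We obtain an lc pair $(X,\Delta+D)$ whose only lc place is $F$. So $F$ is a Koll\'ar component over $x$.

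Finally, \eqref{eq.above} gives $\hvol(F)\le(1-\delta)^{-d}\,\hvol(v)$. Since $\delta\le1/\Lambda_0$, a suitable choice of $\Lambda_0$ completes the proof.
\end{proof}

\begin{corollary}\label{cor.lcplace}
Let $(X,\Delta)$ be klt of dimension $d$ and let $(X,\Delta+D)$ be lc, where $\Delta$ and $D\ge0$ have coefficients in $\frac1n\Z$. Suppose that the closed point $x$ is an lc center. Then $(X,\Delta+D)$ has an lc place $F$ which is a Koll\'ar component over $x\in(X,\Delta)$ and satisfies $A_{X,\Delta}(F)\le C(d,n)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm.main} to $(X,\Delta+(1-\frac1{n'})D)$, and use Lemma \ref{lem.acc}.
\end{proof}

Our constants come from the boundedness theorems in Theorem \ref{thm.known} and are not explicit. Those theorems are also unavailable in positive characteristic, where the comparison between $F$-signature and log discrepancies began.

\begin{question}
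Does every $\Q$-Gorenstein strongly $F$-regular singularity of dimension $d$ have a plt blow-up whose exceptional divisor has log discrepancy bounded in terms of $d$?
\end{question}

\end{document}
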